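\documentclass[11pt, notitlepage]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{esint}
\usepackage{a4wide}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\PV}{\mathrm{P.V.}}
\newcommand{\bx}{\bar x}
\newcommand{\by}{\bar y}
\newcommand{\ba}{\bar a}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{Gradient H\"older regularity for fractional $(p,q)$-Laplace equations in the full range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that local weak solutions of
$$
(-\Delta_p)^s u+(-\Delta_q)^t u=0
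$$
are locally of class $C^{1,\alpha}$ for all $s,t\in(0,1)$ and all $p,q\in(1,\infty)$. In particular, this settles the interior $C^{1,\alpha}$ conjecture for fractional $p$-harmonic functions. We also obtain a scale invariant Lipschitz estimate, and deduce that entire solutions of at most linear growth are affine. The proof combines the Ishii--Lions method with a De Giorgi iteration when the linearized operator has positive order, and with a Campanato iteration when it does not.
\end{abstract}

\noindent Keywords: Fractional $p$-Laplacian, nonlocal equations of mixed order, gradient regularity, Liouville theorem.

\noindent\textit{2020 Mathematics Subject Classification: 35B65, 35B53, 35J70, 35J75, 35R09.}

\tableofcontents

\section{Introduction}
This paper concerns the interior regularity of weak solutions of
\begin{equation}\label{main}
(-\Delta_p)^s u+(-\Delta_q)^t u=0,
\end{equation}
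where $s,t\in(0,1)$, $p,q\in(1,\infty)$ and
$$
(-\Delta_p)^s u(x)=\PV\int_{\R^N}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{N+sp}}\,dy .
$$
Garain and Lindgren \cite{GL25} showed, when $\min(p,q)\le2$, that solutions are H\"older continuous with every exponent below $\min(1,\max(\frac{sp}{p-1},\frac{tq}{q-1}))$. They also recorded the expectation that solutions are continuously differentiable. We prove that the gradient is H\"older continuous, with no restriction on the parameters.

\subsection{Main result}
The definitions are collected in Section \ref{sec:prel}. Since the two operators may be interchanged, the ordering assumed below is only a choice of labels.

\begin{Theorem}\label{teo:main}
Let $N\ge1$, $s,t\in(0,1)$ and $p,q\in(1,\infty)$, with $p(1-s)\le q(1-t)$. There are $\alpha\in(0,1)$ and $C>0$, depending only on $N,s,p,t,q$, such that every local weak solution $u$ of \eqref{main} in a bounded open set $\Omega\subset\R^N$ belongs to $C^{1,\alpha}_{\rm loc}(\Omega)$.

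More precisely, let $B_r(x_0)\Subset\Omega$ and let $\mathcal M$ be a positive number with
$$
\mathcal M\ge\|u\|_{L^\infty(B_r(x_0))}+\mathrm{Tail}_{p-1,sp}(u;x_0,r)+\mathrm{Tail}_{q-1,tq}(u;x_0,r).
$$
Then
\begin{equation}\label{mainest}
\|\nabla u\|_{L^\infty(B_{r/2}(x_0))}\le\frac{C\mathcal M}{r},\qquad
[\nabla u]_{C^\alpha(B_{r/2}(x_0))}\le\frac{C(1+\mathcal A)\mathcal M}{r^{1+\alpha}},
\end{equation}
where $\mathcal A=r^{sp-tq}\mathcal M^{q-p}$ if $p(1-s)<2\le q(1-t)$, and $\mathcal A=0$ otherwise.

If $p(1-s)\ge2$, then $\alpha$ may be any positive number smaller than $\min(1,p-2,q-2)$, with $C$ depending also on $\alpha$.
\end{Theorem}

\begin{Remark}
The choice $(t,q)=(s,p)$ shows that solutions of $(-\Delta_p)^su=0$ are locally $C^{1,\alpha}$ for all $s\in(0,1)$ and $p\in(1,\infty)$, and that \eqref{mainest} holds for them with $\mathcal A=0$. The proof also covers $(-\Delta_p)^su+A(-\Delta_q)^tu=0$ for any $A>0$, with the same $C$ and $\alpha$ and with $\mathcal A$ multiplied by $A$.
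\end{Remark}

The next statement removes the conditions on the parameters from \cite[Corollary 1.4]{GL25} and allows linear growth.

\begin{Corollary}\label{cor}
Let $u$ be a local weak solution of \eqref{main} in every ball of $\R^N$, with $|u(x)|\le C(1+|x|)$. Then $u$ is affine. It is constant unless $sp>p-1$ and $tq>q-1$.
\end{Corollary}
\begin{proof}
We have $\mathrm{Tail}_{p-1,sp}(u;0,r)=O(r)$ as $r\to\infty$. This follows from the growth of $u$ if $sp>p-1$, and from $u\in L^{p-1}_{sp}(\R^N)$ otherwise. The same holds for the other tail, so we may take $\mathcal M=O(r)$ in \eqref{mainest}. Thus $u$ is globally Lipschitz, and it is affine if $\mathcal A=0$, in particular if $sp>p-1$ and $tq>q-1$.

Suppose instead that, say, $tq\le q-1$. A Lipschitz function in $L^{q-1}_{tq}(\R^N)$ is then $o(|x|)$ at infinity. The argument above now allows $\mathcal M=o(r)$, and hence $\nabla u=0$.
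\end{proof}

\subsection{Comments on the main result}
At a point where $\nabla u\neq0$, the linearization of $(-\Delta_p)^s$ has order $2-p(1-s)$. For $p(1-s)\ge2$ it has no evident smoothing effect, and it was suggested in \cite{GJS} that solutions need not be Lipschitz when $p(1-s)>2$. Theorem \ref{teo:main} shows that they are. The reason is that the kernel of the linearized operator is then integrable, or nearly so, and its mass acts as a positive term of order zero. Formally, differentiating $(-\Delta_p)^su=0$ gives
$$
(p-1)\nabla u(x)\int_{\R^N}\frac{|u(x)-u(y)|^{p-2}}{|x-y|^{N+sp}}\,dy=(N+sp)\int_{\R^N}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))(x-y)}{|x-y|^{N+sp+2}}\,dy .
$$
This identity is not used, but it motivates Sections \ref{sec:lip} and \ref{sec:I}.

We do not determine the best exponent $\alpha$, and we do not know whether the factor $1+\mathcal A$ is needed. The constants are not claimed to be stable as $s,t\to1$. Right-hand sides and modulating coefficients are not considered.

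\subsection{Known results}
We begin with the equation $(-\Delta_p)^su=0$. H\"older continuity was proved in \cite{DKP,Lin}, and explicit exponents were found in \cite{BLS,GL24}. For $p>2$, every exponent below $\min(1,\frac{sp}{p-2})$ is reached in \cite{BDLMS}. Biswas and Topp \cite{BT} and Biswas and Sen \cite{BS} obtained Lipschitz continuity for $p<2/(1-s)$.

The first $C^{1,\alpha}$ result is due to Giovagnoli, Jesus and Silvestre \cite{GJS} and covers $2\le p<2/(1-s)$; see \cite{GJ} for right-hand sides. Zhang \cite{Zha} treated globally bounded solutions for $N\ge2$, $1<p<2$ and $sp>p-1$, and showed in that range that globally Lipschitz solutions are affine. To our knowledge, continuity of the gradient was open for $1<p<2$ with $sp\le p-1$, and even Lipschitz continuity was open for $p\ge2/(1-s)$.

For \eqref{main}, explicit H\"older exponents appear in \cite{GKS,BT,GL25}. Lipschitz continuity is proved in \cite{BS} when $p\le q$, $tq\le sp$ and $sp>p-2$. Fang and Zhang \cite{FZ} established an a priori $C^{1,\alpha}$ estimate for $C^1$ solutions when $2\le p<q$, $s\le t$, $sp\ge p-1$, $tq>q-1$ and $tq\le sp+\min(1,q-p)$. Both \cite{BS} and \cite{FZ} allow a modulating coefficient.

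Several of our tools come from these works. The method of Ishii and Lions \cite{IL}, adapted to nonlocal equations in \cite{BCI}, was brought to the fractional $p$-Laplacian in \cite{BT}. Section \ref{sec:II} follows the outline of \cite{GJS}: either the gradient decays, or the solution is close to a plane, in which case the Ishii--Lions method and linear theory apply. Our proof of this alternative is different, as it passes flatness from small scales to large ones. Lemmas \ref{lem:bdd} and \ref{lem:touch} and Proposition \ref{prop:holder} adapt arguments of \cite{DKP}, \cite{KKL} and \cite{Sil,Lin}, respectively. The idea of controlling a tail up to a polynomial, used in Lemma \ref{lem:far}, occurs in \cite{DSV}.

\subsection{Plan of the paper}
Section \ref{sec:prel} fixes the notation and proves that solutions are continuous. Section \ref{sec:lip} contains the Lipschitz estimate for all parameters. The proof of Theorem \ref{teo:main} is completed in Section \ref{sec:I} for $p(1-s)\ge2$ and in Section \ref{sec:II} for $p(1-s)<2$.

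\section{Preliminaries}\label{sec:prel}
\subsection{Notation}
\begin{itemize}
\item $B_r(x_0)$ is an open ball, $B_r=B_r(0)$, and $\delta_hu(x)=u(x+h)-u(x)$.
\item We write $(p_1,s_1)=(p,s)$, $(p_2,s_2)=(q,t)$ and, for $i=1,2$,
$$
J_i(a)=|a|^{p_i-2}a,\quad k_i(z)=|z|^{-N-s_ip_i},\quad \sigma_i=2-p_i(1-s_i),\quad \nu_i=\min(1,p_i-1).
$$
Thus $\sigma_2\le\sigma_1<2$, and $\sigma_i\le0$ forces $p_i>2$. We put $\nu=\min(\nu_1,\nu_2)$ and $P=\max(p,q)$.
\item We fix an integer $m\ge2P$ with $m(p_i-1)\ge p_i$ for $i=1,2$. We fix $\theta\in(0,\nu/2]$ such that $2\theta\le\min(\nu(2-\sigma_i),\sigma_i,s_ip_i)$ whenever $\sigma_i>0$.
\item We fix a radially nonincreasing $\chi\in C_0^\infty(B_1)$ with $\chi=1$ in $B_{1/2}$, and set $\chi_r=\chi(\cdot/r)$.
\item A constant is \emph{universal} if it depends only on $N,s,p,t,q$. Unless otherwise stated, $c$ and $C$ are positive universal constants.
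\end{itemize}

\subsection{Tail spaces and weak solutions}
The space $L^{p-1}_{sp}(\R^N)$ consists of the measurable $u$ with $\int_{\R^N}|u|^{p-1}(1+|y|)^{-N-sp}dy<\infty$, and
$$
\mathrm{Tail}_{p-1,sp}(u;x_0,r)=\Big(r^{sp}\int_{\R^N\setminus B_r(x_0)}\frac{|u(y)|^{p-1}}{|y-x_0|^{N+sp}}\,dy\Big)^{\frac1{p-1}}.
$$
We work with the operators
$$
\mathcal L=A_1(-\Delta_p)^s+A_2(-\Delta_q)^t,\qquad A_1,A_2>0,\quad A_1+A_2=1 .
$$

\begin{Definition}[Local weak solution]
A function $u$ which lies in $W^{s_i,p_i}_{\rm loc}(\Omega)\cap L^{p_i-1}_{s_ip_i}(\R^N)$ for $i=1,2$ is a local weak solution of $\mathcal Lu=0$ in $\Omega$ if
$$
\sum_iA_i\iint_{\R^N\times\R^N}J_i(u(x)-u(y))(\varphi(x)-\varphi(y))k_i(x-y)\,dx\,dy=0
$$
for all $\varphi\in W^{s,p}(\Omega)\cap W^{t,q}(\Omega)$ with compact support in $\Omega$.
\end{Definition}

From now on, a \emph{solution} is a local weak solution for some choice of $A_1,A_2$. Universal constants do not depend on this choice. If $u$ is a solution, so are $-u$ and $(u(x_0+r\,\cdot)-b)/M$. The latter has coefficients proportional to $A_iM^{p_i-1}r^{-s_ip_i}$.

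The contribution of distant points to $\mathcal Lu(x)$ is $F^r(x,u(x))$, where
$$
F^r=\sum_iA_iF^r_i,\qquad F_i^r(x,a)=\int_{\R^N}J_i(a-u(y))\,\big((1-\chi_r)k_i\big)(x-y)\,dy .
$$
The functions $F_i^r$, and $F_i^r-F_i^R$ for $r\le R$, are nondecreasing in $a$. They are smooth in $x$, and
\begin{equation}\label{DF}
|D_x^jF_i^r(x,a)|\le C(j)\int_{|x-y|\ge r/2}\frac{|a-u(y)|^{p_i-1}}{|x-y|^{N+s_ip_i+j}}\,dy .
\end{equation}

\subsection{Elementary inequalities}
For $a>b$ we have
\begin{equation}\label{J}
c(a-b)(|a|+|b|)^{p_i-2}\le J_i(a)-J_i(b)\le C(a-b)(|a|+|b|)^{p_i-2},
\end{equation}
and the right-hand side is at most $C(a-b)^{\nu_i}(|a|+|b|)^{p_i-1-\nu_i}$.

Suppose that $\xi\ne0$, $|\psi(z)-\xi\cdot z|\le H|z|^2$ in $B_\ell$, and $H\ell\le C_0|\xi|$. By \eqref{J}, $|J_i(\psi(z))-J_i(\xi\cdot z)|$ is at most $C(C_0)H|z|^2(|\xi||z|)^{p_i-2}$ if $p_i\ge2$, and at most $CH|z|^2|\xi\cdot z|^{p_i-2}$ if $p_i<2$. Since $p_i-2>-1$ and $J_i(\xi\cdot z)$ is odd,
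\begin{equation}\label{PV}
\Big|\int_{B_\ell\setminus B_{\ell'}}J_i(\psi)k_i\,dz\Big|\le C(C_0)|\xi|^{p_i-2}H\ell^{2-\sigma_i},\qquad0<\ell'<\ell .
\end{equation}
We apply \eqref{PV} for $|z|\le|x|$, and the bound $|J_i(|x|^m-|x+z|^m)|\le C|z|^{p_i}$ for $|x|\le|z|\le1$. This gives
\begin{equation}\label{PVm}
\Big|\int_{B_\ell\setminus B_{\ell'}}J_i(|x|^m-|x+z|^m)k_i(z)\,dz\Big|\le C\ell^{2-\sigma_i},\qquad |x|\le1,\quad0<\ell'<\ell\le1 .
\end{equation}

\subsection{Boundedness and continuity}
We include proofs, since we need all values of the parameters and uniformity in $A_1,A_2$.

\begin{Lemma}\label{lem:bdd}
Solutions are locally bounded.
\end{Lemma}
\begin{proof}
Let $B_{2r}\Subset\Omega$, $b\ge0$, $r_n=(1+2^{-n})r$ and $b_n=b+1-2^{-n}$. Set $Y_n=\int_{B_{r_n}}(u-b_n)_+^P$ and $w=(u-b_{n+1})_+$. We test with $w\eta^P$, where $\eta$ is a cut-off function between $B_{r_{n+1}}$ and $B_{(r_n+r_{n+1})/2}$. In $B_{r_n}\times B_{r_n}$ we use, with $\zeta=\eta^{P/p_i}$, the standard inequality from the proof of \cite[Theorem 1.4]{DKP}:
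\begin{align*}
J_i(u(x)-u(y))\big(w\zeta^{p_i}(x)-w\zeta^{p_i}(y)\big)\ge{}&c|w\zeta(x)-w\zeta(y)|^{p_i}\\
&-C\max(w(x),w(y))^{p_i}|\zeta(x)-\zeta(y)|^{p_i}.
\end{align*}
For $y\notin B_{r_n}$ we use $J_i(u(x)-u(y))w(x)\ge-|u(y)|^{p_i-1}w(x)$. If $p_j=P$, we obtain
$$
[w\eta]^P_{W^{s_j,P}(B_{r_n})}\le C^{n+1}\int_{B_{r_n}}(w^p+w^q+w)\,dx\le C^{n+1}Y_n,
$$
because $|\{w>0\}\cap B_{r_n}|\le2^{(n+1)P}Y_n$. Here $C$ depends on $u,r,A_i$, but not on $b$ or $n$. The Sobolev and H\"older inequalities give $Y_{n+1}\le C^{n+1}Y_n^{1+\e}$ for some $\e>0$. As $Y_0$ is small for large $b$, we get $Y_n\to0$, that is, $u\le b+1$ in $B_r$. The same applies to $-u$.
\end{proof}

We write $u^*(x)=\operatorname*{ess\,lim\,sup}_{y\to x}u(y)$.

\begin{Lemma}\label{lem:touch}
Let $u$ be a solution in $\Omega$ and $B=B_\ell(x_0)\Subset\Omega$. Let $\phi\in C^2(\overline B)$ satisfy $\phi\ge u$ a.e.\ in $B$ and $\phi(x_0)=u^*(x_0)$. Assume that $\nabla\phi(x_0)\ne0$, or that $\phi=\phi(x_0)+b|x-x_0|^m$ with $b>0$. If $v=\phi$ in $B$ and $v=u$ elsewhere, then $\mathcal Lv(x_0)\le0$.
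\end{Lemma}
\begin{proof}
Let $v_{\e,\eta}=v+(\e|x-x_0|^m-\eta)\mathbf 1_B$ for $\e,\eta\ge0$. By \eqref{PV} or \eqref{PVm}, the principal value $\mathcal Lv_{\e,\eta}(x)$ converges uniformly for $(x,\e,\eta)$ near $(x_0,0,0)$, so it is continuous there. If $\mathcal Lv(x_0)>0$, there is $\tau\in(0,\ell)$ with $\mathcal Lv_{\e,\eta}>0$ in $B_\tau(x_0)$ for $\e,\eta\le\tau$. Take $\e=\tau$ and a small $\eta>0$. Then $\varphi=(u-v_{\e,\eta})_+$ is a nonzero test function supported in $B_\tau(x_0)$. By the equation and the monotonicity of $J_i$,
$$
0\ge\sum_iA_i\iint J_i(v_{\e,\eta}(x)-v_{\e,\eta}(y))(\varphi(x)-\varphi(y))k_i(x-y)\,dx\,dy=2\int\varphi\,\mathcal Lv_{\e,\eta}\,dx>0,
$$
a contradiction.
\end{proof}

\begin{prop}[H\"older continuity]\label{prop:holder}
Let $u$ be a solution in $B_2(x_0)$ with $|u|\le H$ there, and let $|F^1|\le H'$ in $B_1(x_0)\times[-H,H]$. Then $\osc_{B_r(x_0)}u\le C(H,H')r^\gamma$ for $r\le1$, where $\gamma>0$ is universal.
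\end{prop}
\begin{proof}
We take $x_0=0$ and set $r_j=4^{-j}r_0$, $M_j=2(H+1)4^{-j\gamma}$ for $j\in\mathbb Z$, where $r_0\le1/4$. We construct nested intervals $I_j$ of length $M_j$ with $u\in I_j$ a.e.\ in $B_{r_j}\cap B_2$. For $j\le0$ let $I_j=[-M_j/2,M_j/2]$.

Suppose that $I_j$ is known for some $j\ge0$. After a change of sign if necessary, $w=(u(r_j\cdot)-\max I_j)/M_j$ satisfies $w\le0$ in $B_1$, $w\le-1/2$ in half of $B_1$, and $w(y)\le(4|y|)^\gamma-1$ for $1\le|y|<2/r_j$. We claim that $w\le-\delta$ in $B_{1/4}$ for a universal $\delta$. This produces $I_{j+1}$ if $4^{-\gamma}\ge1-\delta$.

If the claim fails, some function $\phi=b+\delta|4x|^m$ touches $w^*$ from above in $B_1$ at a point $\bx\in B_{1/2}$, and $-2\delta<\phi(\bx)\le0$. Let $v=\phi$ in $B_{1/4}(\bx)$ and $v=w$ elsewhere. Lemma \ref{lem:touch} gives
$$
\sum_iA_iM_j^{p_i-1}r_j^{-s_ip_i}\,\PV\int J_i(v(\bx)-v(\bx+z))\chi(r_jz)k_i(z)\,dz\le H'.
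$$
The set $\{w\le-1/2\}\cap B_1\setminus B_{1/4}(\bx)$ has measure at least $|B_1|/4$. By \eqref{PVm}, each principal value is therefore at least
$$
c-C\delta^{p_i-1}-C\int_{|y|>1}\big(2\delta+(4|y|)^\gamma-1\big)^{p_i-1}k_i(y)\,dy\ge\frac c2,
$$
for small universal $\delta$ and $\gamma$. Since $\gamma(p_i-1)\le s_ip_i$, we find $c\sum_iA_ir_0^{-s_ip_i}\le2H'$. This is false for $r_0$ small in terms of $H'$.
\end{proof}

By Lemma \ref{lem:bdd} and Proposition \ref{prop:holder}, we may and do assume that solutions are continuous in $\Omega$.

\section{Lipschitz regularity}\label{sec:lip}
Replacing $u$ by $u(x_0+r\,\cdot)/\mathcal M$ reduces Theorem \ref{teo:main} to solutions in $B_1$ with $A_2/A_1=r^{sp-tq}\mathcal M^{q-p}$ and
\begin{equation}\label{bounds}
\|u\|_{L^\infty(B_1)}\le1,\qquad\int_{\R^N\setminus B_1}|u|^{p_i-1}k_i\,dy\le1,\quad i=1,2 .
\end{equation}

\subsection{Normalized solutions}
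The term of order zero is weak when $u$ is almost constant. We therefore pass to a scale at which the oscillation is of unit size, at the price of a weaker bound on the tails.

\begin{Lemma}\label{lem:red}
Let $u$ be a solution in $B_1$ satisfying \eqref{bounds}, let $x_0\in B_{3/4}$ and put $C_1=3200$. There is $\tau\in[0,1/40]$ such that $|u(x)-u(x_0)|\le C_1|x-x_0|^2$ in $B_1\setminus B_\tau(x_0)$. Moreover, if $\tau>0$, then $v=(u(x_0+\tau\,\cdot)-u(x_0))/(C_1\tau^2)$ is a solution in $B_{10}$ with
\begin{equation}\label{norm}
v(0)=0,\quad\sup_{B_1}|v|=1,\quad\sup_{B_{10}}|v|\le100,\quad\int_{\R^N}\frac{|v(y)|^{p_i-1}}{(1+|y|)^{N+s_ip_i+m}}\,dy\le C_*
\end{equation}
for $i=1,2$, where $C_*$ is universal.
\end{Lemma}
\begin{proof}
Let $o(r)=\sup_{B_r(x_0)}|u-u(x_0)|\le2$. Let $\tau$ be the supremum of the $r\le1/4$ with $o(r)>C_1r^2$, and $\tau=0$ if there are none. Then $\tau\le1/40$ and the first assertion holds. If $\tau>0$, then $o(\tau)=C_1\tau^2$ and $|v(y)|\le\max(1,|y|^2)$ for $|y|\le1/(4\tau)$. By \eqref{bounds}, the remaining $y$ contribute at most $C\tau^{m+s_ip_i-2(p_i-1)}$ to the integral. Since $m\ge2P$, \eqref{norm} follows.
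\end{proof}

A solution in $B_{10}$ satisfying \eqref{norm} is called \emph{normalized}. For such a solution $u$ we set
$$
\kappa_i=\int_{\R^N}\frac{|u(y)|^{p_i-2}}{(1+|y|)^{N+s_ip_i}}\,dy\quad(p_i\ge2),\qquad\kappa'=\sum_{p_i\ge2}A_i(1+\kappa_i),\qquad\kappa=\kappa'+\sum_{p_i<2}A_i\ge1 .
$$
These numbers are finite but have no universal bound.

\begin{Lemma}\label{lem:far}
There is a universal $r_*\in(0,1/8]$ such that, for a normalized solution and $(x,a)\in B_3\times[-100,100]$,
$$
\sum_{j=0}^2|D_x^jF^{r_*}(x,a)|\le C\kappa,\qquad\sum_{p_i\ge2}A_i\,\partial_aF_i^{r_*}(x,a)\ge c\kappa' .
$$
\end{Lemma}
\begin{proof}
Let $g=F^1(\cdot,0)$. By \eqref{DF} and \eqref{norm}, $|D^mg|\le C$ in $B_5$. For $|a|\le100$, \eqref{J} gives $|J_i(a-u)-J_i(-u)|\le C(1+|u|^{(p_i-2)_+})$. Hence
\begin{equation}\label{Fg}
|D_x^j(F^r(x,a)-g(x))|\le C(r)\kappa\qquad\text{for }x\in B_5,\ j\le2,\ r\le1 .
\end{equation}
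Let $B_\eta(x_1)\subset B_1$. The maximum of $u-201\eta^{-m}|x-x_1|^m$ over $\overline B_3$ is attained in $B_\eta(x_1)$. At that point, Lemma \ref{lem:touch} with $\ell=1/2$ and \eqref{PVm} give $F^1(x,u(x))\le C(\eta)$. Likewise $F^1(x,u(x))\ge-C(\eta)$ somewhere in $B_\eta(x_1)$. By continuity and \eqref{Fg}, every such ball contains a point where $|g|\le C(\eta)\kappa$. The Taylor polynomial $Q$ of $g$ of degree $m-1$ at the origin thus satisfies
$$
\sup_{B_1}|Q|\le C(\eta)\kappa+2\eta\sup_{B_1}|\nabla Q|\le C(\eta)\kappa+C\eta\sup_{B_1}|Q| .
$$
A small universal $\eta$ gives $\|g\|_{C^2(B_5)}\le C\kappa$. With \eqref{Fg}, this proves the upper bounds for any fixed radius.

For $p_i\ge2$ and $r\le1$ we have
$$
\partial_aF_i^r(x,a)=(p_i-1)\int|a-u(y)|^{p_i-2}\big((1-\chi_r)k_i\big)(x-y)\,dy\ge c\kappa_i-C .
$$
This proves the lower bound if $\kappa$ exceeds a universal constant. Otherwise $F^1$ is universally bounded, and Proposition \ref{prop:holder} applies at every point of $\overline B_1$. By \eqref{norm} there are then two balls in $B_2$, of universal radius $2r_*$, on which $|u|\le1/4$ and $|u|\ge3/4$, respectively. On one of them $|a-u|\ge1/4$. So $\partial_aF_i^{r_*}\ge c$, and therefore $\partial_aF_i^{r_*}\ge c(1+\kappa_i)$.
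\end{proof}

\subsection{A two-point estimate}
The following form of the Ishii--Lions argument is used here and again in Section \ref{sec:II}.

\begin{Lemma}\label{lem:two}
Let $\ba=\bx-\by$ and $0<\rho=|\ba|\le\lambda/4$, and let $u$ be a solution near the closure of $B_\lambda(\bx)\cup B_\lambda(\by)$. Suppose that $u(x)-u(y)-\phi(x,y)$ attains its maximum over $B_\lambda(\bx)\times B_\lambda(\by)$ at $(\bx,\by)$. Assume that, for some $L>0$, $C_0\ge1$ and $g\in(0,1)$,
\begin{enumerate}
\item[(i)] $\phi$ is $C_0L$-Lipschitz, it is $C^2$ with $|D^2\phi|\le C_0L/\rho$ in $B_{\rho/4}(\bx)\times B_{\rho/4}(\by)$, and $|\nabla_x\phi|,|\nabla_y\phi|\ge L/C_0$ at $(\bx,\by)$;
\item[(ii)] $\phi(\bx+z,\by+z)-\phi(\bx,\by)\le C_0L\rho|z|/\lambda$ for $z\in B_\lambda$;
\item[(iii)] $2\phi(\bx,\by)-\phi(\bx+\ba,\by)-\phi(\bx,\bx)\ge gL\rho$.
\end{enumerate}
Put $U(z)=u(\bx)-u(\bx+z)$ and $V(z)=u(\by)-u(\by+z)$. Then the principal values $X_i=\PV\int(J_i(U)-J_i(V))\chi_\lambda k_i\,dz$ exist in $(-\infty,\infty]$, and
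\begin{equation}\label{two1}
\sum_iA_iX_i+F^\lambda(\bx,u(\bx))-F^\lambda(\by,u(\by))\le0 .
\end{equation}
Moreover, with constants depending also on $C_0$,
\begin{gather}
|U|+|V|\le CL|z|\quad\text{and}\quad V-U\le CL\rho|z|/\lambda\qquad\text{in }B_\lambda\cap\{U<V\},\label{two2}\\
X_i\ge L^{p_i-1}\rho^{1-\sigma_i}\big(cg^{N+P}-C(\rho/\lambda)^\theta\big)\qquad\text{if }\sigma_i>0 .\label{two3}
\end{gather}
\end{Lemma}
\begin{proof}
By maximality, in $B_\lambda$ we have
$$
U\ge U_0:=\phi(\bx,\by)-\phi(\bx+z,\by),\qquad V\le V_0:=\phi(\bx,\by+z)-\phi(\bx,\by),
$$
and $V-U\le\phi(\bx+z,\by+z)-\phi(\bx,\by)$. This gives \eqref{two2}, since $U_0\le U<V\le V_0$ where $U<V$. The principal values of $J_i(U_0)k_i$ and $J_i(V_0)k_i$ converge at the origin by \eqref{PV}, so $X_i$ exists. To get \eqref{two1}, apply Lemma \ref{lem:touch} to $u$ in $B_\ell(\bx)$ and to $-u$ in $B_\ell(\by)$, add, and let $\ell\to0$.

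For \eqref{two3} we may scale so that $L=\rho=1$. Let $\ell=\lambda^{-\nu/2}/4$. By \eqref{PV}, the ball $B_\ell$ contributes at least $-C\ell^{2-\sigma_i}\ge-C\lambda^{-\theta}$ to $X_i$. By \eqref{two2} and \eqref{J}, the negative part of the integrand contributes, outside $B_\ell$, at most
$$
C\lambda^{-\nu_i}\int_\ell^\lambda\tau^{-\sigma_i}\,d\tau\le C\lambda^{-\nu_i}\big(\ell^{-1}+\lambda^{(1-\sigma_i)_+}\log\lambda\big)\le C\lambda^{-\theta}.
$$
Here we used $\nu_i-(1-\sigma_i)_+=\min(\nu_i,\sigma_i,s_ip_i)\ge2\theta$. Finally, (iii) says that $U_0(\ba)-V_0(\ba)\ge g$. In $B_{cg}(\ba)$ we thus have $U_0-V_0\ge g/2$ and $|U_0|+|V_0|\le C$. So $J_i(U)-J_i(V)\ge cg^P$ in this ball, which contributes at least $cg^{N+P}$.
\end{proof}

We will use the function
$$
\omega(\rho)=\frac{\rho}{1+\rho^\beta},\qquad\beta=\frac{\theta}{4(N+P)} .
$$
It satisfies $0<\omega'\le1$, and $\omega(\rho)\ge\rho/3$ for $\rho\le5$. For $\rho\le1$,
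\begin{equation}\label{omega}
\omega'(\rho)\ge\tfrac14,\qquad|\omega''(\rho)|\le C/\rho,\qquad2\omega(\rho)-\omega(2\rho)\ge c\rho^{1+\beta}.
\end{equation}

\subsection{The Lipschitz estimate}
\begin{prop}[Lipschitz regularity of normalized solutions]\label{prop:lip}
A normalized solution satisfies $|u(x)-u(y)|\le C|x-y|$ for $x,y\in B_1$.
\end{prop}
\begin{proof}
Let $\eta(x)=1-|x|^2/4$ and $M=2(P+1)/\nu$. For $\e>0$ put
$$
L_0=\max_{x\in\overline B_2,\ y\in\overline B_3}\frac{\eta(x)^M(u(x)-u(y)-\e)_+}{\omega(|x-y|)} .
$$
The quotient vanishes near the diagonal, so the maximum is attained at some $(\bx,\by)$. It suffices to bound $L_0$ by a universal constant. We assume that $L_0$ is large and derive a contradiction.

\emph{Step 1: setup.} Put $\psi=L_0\eta^{-M}$, $L=\psi(\bx)\ge L_0$, $\lambda=L^{-1/M}=L_0^{-1/M}\eta(\bx)$, $\ba=\bx-\by$ and $\rho=|\ba|$. Then
$$
L\rho/3\le d:=u(\bx)-u(\by)=\e+L\omega(\rho)\le200 .
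$$
Hence $\rho\le C/L$ and $\rho/\lambda\le C\rho^{1/2}$. Since $\lambda/\eta(\bx)$ is small, $B_{4\lambda}(\bx)\subset B_2$, and in this ball $\psi\le2L$, $|\nabla\psi|\le L/\lambda$ and $|D^2\psi|\le L/\lambda^2$. In particular,
\begin{equation}\label{almostlip}
|u(y)-u(y')|\le d+2L|y-y'|\qquad\text{for }y,y'\in B_{4\lambda}(\bx).
\end{equation}
By \eqref{omega}, Lemma \ref{lem:two} applies to $\phi(x,y)=\psi(x)\omega(|x-y|)$ with a universal $C_0$ and $g=c\rho^\beta$. If $\sigma_i>0$, then \eqref{two3} gives
\begin{equation}\label{Xpos}
X_i\ge L^{p_i-1}\rho^{1-\sigma_i}(c\rho^{\theta/4}-C\rho^{\theta/2})\ge cL^\nu\rho .
\end{equation}

\emph{Step 2: if $\sigma_i\le0$, then}
\begin{equation}\label{Xneg}
X_i\ge-C\rho\lambda^{-1-P}=-CL^{\nu/2}\rho .
\end{equation}
Let $W(z)=|u(\bx)-u(\bx+z)|+|u(\by)-u(\bx+z)|\ge d$. For $\tau\in(0,1/6]$ to be chosen, let $r$ be the least number such that
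\begin{equation}\label{stop}
W(z)\le\tau L(r+|z|)\qquad\text{for }|z|\le2\lambda .
\end{equation}
Taking $z=0$ shows that $r\ge2\rho$. Equality holds at some $z_0$, and $r_0:=r+|z_0|\le C/(\tau L)$. Thus $r/\lambda\le r_0/\lambda\le C\tau^{-1}L^{-1/2}$. Define
$$
\zeta(z)=(r+|z|)^{-N-s_ip_i},\qquad\tilde\zeta=\chi_\lambda\zeta,\qquad\mathcal K=\int W^{p_i-2}\tilde\zeta\,dz .
$$
In $B_{\tau r_0/8}(z_0)$, \eqref{almostlip} gives $W\ge\tau Lr_0/2-2d$, and hence $W\ge\tau Lr_0/6$. Since $\sigma_i\le0$,
\begin{equation}\label{Klow}
\mathcal K\ge c(\tau)L^{p_i-2}r_0^{-\sigma_i}\ge c(\tau)L^{p_i-2}r^{-\sigma_i}.
\end{equation}

We split $k_i=\zeta+(k_i-\zeta)$. By a change of variables, $\int(J_i(U)-J_i(V))\tilde\zeta\,dz$ equals
\begin{align*}
&\int\big[J_i(u(\bx)-u(\bx+z))-J_i(u(\by)-u(\bx+z))\big]\tilde\zeta(z)\,dz\\
&\qquad+\int J_i(u(\by)-u(\bx+z))\big[\tilde\zeta(z)-\tilde\zeta(z+\ba)\big]dz .
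\end{align*}
The first integral is at least $cd\mathcal K\ge cL\rho\mathcal K$ by \eqref{J}. Since $\rho\le r/2$,
$$
|\tilde\zeta(z)-\tilde\zeta(z+\ba)|\le\frac{C\rho\,\tilde\zeta(z)}{r+|z|}+C\rho\lambda^{-N-s_ip_i-1}\mathbf 1_{B_{2\lambda}}(z).
$$
By \eqref{stop}, the second integral is at least $-C\tau L\rho\mathcal K-C\rho\lambda^{-1-P}$. We fix a universal $\tau$ so that the sum of the two is at least $cL\rho\mathcal K-C\rho\lambda^{-1-P}$.

For the kernel $k_i-\zeta\ge0$, only the set $\{U<V\}$ contributes negatively. There \eqref{two2} holds, so also $|V|\le|U|+Cd\le CW$. We use $k_i-\zeta\le k_i$ for $|z|\le r$ and $k_i-\zeta\le Cr\zeta/|z|$ for $|z|\ge r$. By \eqref{J} and \eqref{Klow},
$$
\int(J_i(V)-J_i(U))_+\chi_\lambda(k_i-\zeta)\,dz\le\frac{CL\rho}{\lambda}\big(L^{p_i-2}r^{1-\sigma_i}+r\mathcal K\big)\le C\frac r\lambda L\rho\mathcal K .
$$
As $r/\lambda$ is small, \eqref{Xneg} follows.

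\emph{Step 3: conclusion.} The function $F^\lambda-F^{r_*}$ is nondecreasing in $a$. In $B_3\times[-100,100]$ its $x$-gradient is at most $C\lambda^{-1-P}$. Together with Lemma \ref{lem:far}, this gives
$$
F^\lambda(\bx,u(\bx))-F^\lambda(\by,u(\by))\ge\rho\,(c\kappa'L-C\kappa-CL^{\nu/2}).
$$
We insert this, \eqref{Xpos} and \eqref{Xneg} in \eqref{two1}. Since $\kappa'+\sum_{\sigma_i>0}A_i\ge\kappa\ge1$, we get $cL^\nu\le CL^{\nu/2}$. This is false for large $L_0$.
\end{proof}

Lemma \ref{lem:red} and Proposition \ref{prop:lip} immediately give the first estimate in \eqref{mainest}:

\begin{Theorem}[Lipschitz regularity]\label{teo:lip}
A solution in $B_1$ satisfying \eqref{bounds} is Lipschitz in $B_{3/4}$, with a universal constant.
\end{Theorem}

For the second estimate it suffices to find, for such a solution and each $x_0\in B_{1/2}$, a vector $\xi$ with
\begin{equation}\label{goal}
|u(x)-u(x_0)-\xi\cdot(x-x_0)|\le C(1+\mathcal A)|x-x_0|^{1+\alpha}\qquad\text{in }B_{1/16}(x_0).
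\end{equation}
Here $\mathcal A=A_2/A_1$ if $\sigma_2\le0<\sigma_1$, and $\mathcal A=0$ otherwise. Indeed, \eqref{goal} implies $\xi=\nabla u(x_0)$. Comparing the expansions at two nearby points $x_0,x_1$ in the ball $B_{|x_0-x_1|}(x_0)$ then bounds $|\nabla u(x_0)-\nabla u(x_1)|$ by $C(1+\mathcal A)|x_0-x_1|^\alpha$.

\section{Case I: $p(1-s)\ge2$}\label{sec:I}
In this section $\sigma_1,\sigma_2\le0$, so $p,q>2$ and $\kappa'=\kappa$. We fix $0<\alpha<\gamma<\gamma_1:=\min(1,p-2,q-2)$. Constants may depend also on $\alpha$ and $\gamma$.

\subsection{An estimate for a single scale}
\begin{Lemma}\label{lem:scale}
Let $k\in C_0^\infty(\R^N)$ be even and supported in $\overline B_1$. Let $|\xi|\le C_0$, and $|w|\le C_0$ in $B_2$. Then
$$
G(x)=\int J_i(\xi\cdot(x-y)-w(y))\,k(x-y)\,dy
$$
satisfies $[\nabla G]_{C^\gamma(B_1)}\le C(C_0,k)\|w\|_{L^\infty(B_2)}$.
\end{Lemma}
\begin{proof}
Let $f=J_i'$. On bounded sets, $f$ is $\gamma_1$-H\"older continuous, $|f'(b)|\le C|b|^{\gamma_1-1}$ and $|f''(b)|\le C|b|^{\gamma_1-2}$. Put $\Delta(b)=f(b-w)-f(b)$ for a bounded number $w$. Distinguishing $|w|\le|b|/2$ and $|w|>|b|/2$, we get $|\Delta(b)|\le C|w||b|^{\gamma_1-1}$. We claim that, with $b_0=\min(|b|,|b'|)$,
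$$
|\Delta(b)-\Delta(b')|\le C|w||b-b'|^\gamma b_0^{\gamma_1-\gamma-1}.
$$
If $|b-b'|\ge b_0/2$, this follows from the previous bound. Otherwise, the left-hand side is at most $C|w||b-b'|b_0^{\gamma_1-2}$ when $|w|\le b_0/2$, and at most $C|b-b'|^{\gamma_1}$ when $|w|>b_0/2$. The claim follows in both cases.

Write $b=\xi\cdot(x-y)$ and $w=w(y)$. As $k$ is even, $G(x)=\int\Psi\,k(x-y)\,dy$ with
$$
\Psi=J_i(b-w)-J_i(b)=-w\int_0^1f(b-\vartheta w)\,d\vartheta .
$$
Thus $\nabla G=\int\xi\Delta(b)k(x-y)\,dy+\int\Psi\,\nabla k(x-y)\,dy$. The $C^\gamma$ norm of $\Psi$ in $x$ is at most $C|w|$, which handles the second term. The first is handled by the bounds on $\Delta$, because
$$
|\xi|\int_{B_2}|\xi\cdot(x-y)|^{\gamma_1-1}dy+|\xi|^{1+\gamma}\int_{B_2}|\xi\cdot(x-y)|^{\gamma_1-\gamma-1}dy\le C|\xi|^{\gamma_1}.\qedhere
$$
\end{proof}

\subsection{Improved affine approximation}
\begin{prop}[Pointwise $C^{1,\alpha}$ regularity]\label{prop:camp}
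For a normalized solution there is $\xi$ with $|\xi|\le C$ and $|u(x)-\xi\cdot x|\le C|x|^{1+\alpha}$ in $B_1$.
\end{prop}
\begin{proof}
By Proposition \ref{prop:lip} and $\sigma_i\le0$, the integrals defining $\mathcal Lu$ converge absolutely in $B_1$ and are continuous there. So $\mathcal Lu=0$ pointwise in $B_1$. For $j\ge0$ let $r_j=2^{-j}r_*$ and
$$
E_j=\min_{\xi}\sup_{B_{r_j}}|u-\xi\cdot x|,\qquad S_j=\max\Big(1,\max_{l\le j}\frac{E_l}{r_l^{1+\alpha}}\Big),\qquad\mu_j=\frac1{r_j}\sup_{B_{2r_j}}|u|\le C .
$$
Let $\xi_j$ realize $E_j$. Then $|\xi_j|\le2\mu_j$ and $|\xi_l-\xi_{l+1}|\le CS_jr_l^\alpha$ for $l<j$. It is therefore enough to bound $S_j$ uniformly. Clearly $S_0\le C$ and $S_{j+1}\le4S_j$.

Fix $\e\in(0,\gamma-\alpha)$ with $\e\le|\sigma_i|$ whenever $\sigma_i<0$. Put $A_0=\sum_{\sigma_i=0}A_i$ and
$$
b_j=\kappa r_j^\e+A_0\sum_{l=0}^j2^{-(j-l)\e}\mu_l^\gamma,\qquad d_j=\partial_aF^{r_j}(0,0).
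$$
The sequence $d_j$ is nondecreasing, and $d_j\ge c\kappa$ by Lemma \ref{lem:far}.

\emph{Step 1: expansion of $F^{r_j}$.} Fix $j$, and write $r=r_j$, $\xi=\xi_j$, $w=u-\xi\cdot x$ and $\mathcal E=S_jr^{1+\alpha}$. For $l\le j$,
\begin{equation}\label{wgrowth}
\sup_{B_{2r_l}}|w|\le C\min\big(2^{(j-l)(1+\alpha)}\mathcal E,\ (\mu_l+\mu_j)r_l\big).
\end{equation}
Let $\Theta_l=\sum_iA_i(\mu_l+\mu_j)^{p_i-2}r_l^{-\sigma_i}$. Then $\Theta_l\le C(r_l^\e+A_0\mu_l^\gamma+A_0\mu_j^\gamma)$, and so
\begin{equation}\label{Theta}
\sum_{l=0}^j2^{-(j-l)(\gamma-\alpha)}\Theta_l\le Cb_j .
\end{equation}
We claim that there is an affine function $\Pi$ with
\begin{equation}\label{expand}
|F^r(x,u(x))-d_j(w(x)-\Pi(x))|\le Cb_j\mathcal E\qquad\text{in }B_r .
\end{equation}

Write $F^r=F^{r_0}+\sum_{l<j}Z_l$, where $Z_l=F^{r_{l+1}}-F^{r_l}$ has the even kernels $(\chi_{r_l}-\chi_{r_{l+1}})k_i$. To estimate $Z_l$, we rescale the variable by $r_l$ and the function $u$ by $(\mu_l+\mu_j)r_l$. Since $J_i'$ is locally $\gamma$-H\"older continuous,
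$$
|\partial_aZ_l(x,a)-\partial_aZ_l(0,0)|\le C2^{-(j-l)\gamma}\Theta_l\qquad\text{for }|x|\le r,\ |a|\le2\mu_jr .
$$
By Lemma \ref{lem:scale}, the gradient of $x\mapsto Z_l(x,\xi\cdot x)$ has $C^\gamma(B_{r_l})$ seminorm at most $C\Theta_lr_l^{-1-\gamma}\sup_{B_{2r_l}}|w|$. Using \eqref{wgrowth}, we conclude that $Z_l(x,u(x))-\partial_aZ_l(0,0)w(x)$ differs in $B_r$ from an affine function by at most $C2^{-(j-l)(\gamma-\alpha)}\Theta_l\mathcal E$.

Next, the first derivatives of $F^{r_0}$ in $(x,a)$ have $C^\gamma$ seminorm at most $C\kappa$ in $B_1\times[-100,100]$. This follows from Lemma \ref{lem:far}, the formula for $\partial_aF_i^r$, and $|J_i'(a-u)-J_i'(a'-u)|\le C|a-a'|^\gamma(1+|u|^{p_i-2})$. So $F^{r_0}(x,u(x))-d_0w(x)$ differs in $B_r$ from an affine function by at most $C\kappa r^{1+\gamma}\le Cb_j\mathcal E$. Summing and using \eqref{Theta} proves \eqref{expand}.

\emph{Step 2: there is $\e_0>0$ such that $b_j\le\e_0d_j$ implies $S_{j+1}=S_j$.} Let $H=\sup_{B_{2r}}|w|\le C\min(\mathcal E,\mu_jr)$; we may assume that $H>0$. Given $x_1\in B_{r/2}$, let $\bx$ maximize $w(x)-2H(40|x-x_1|/r)^2$ over $\overline B_{2r}$. Then $|\bx-x_1|\le r/40$ and $w(x_1)\le w(\bx)$. Moreover, for some $\xi'$ with $|\xi'|\le C\mu_j$,
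$$
u(\bx)-u(\bx+z)\ge\xi'\cdot z-CH|z|^2/r^2\qquad\text{for }|z|\le r .
$$
By the equation at $\bx$, the oddness of $J_i(\xi'\cdot z)$, \eqref{J} and \eqref{Theta},
$$
F^r(\bx,u(\bx))=-\sum_iA_i\int J_i(u(\bx)-u(\bx+z))\chi_rk_i\,dz\le C\Theta_jH\le Cb_j\mathcal E .
$$
Now \eqref{expand} gives $w(\bx)\le\Pi(\bx)+C\e_0\mathcal E$, and hence $w(x_1)-\Pi(x_1)\le r|\nabla\Pi|/40+C\e_0\mathcal E$. The bound from below is symmetric.

Put $H'=\sup_{B_{r/2}}|w-\Pi|$. Since $r|\nabla\Pi|/2\le\sup_{B_{r/2}}|\Pi|\le\mathcal E+H'$, we obtain $H'\le(\mathcal E+H')/20+C\e_0\mathcal E$. Thus $H'\le\mathcal E/8$ for small $\e_0$. As $w(0)=0$, we have $|\Pi(0)|\le H'$. Therefore $E_{j+1}\le2H'\le S_jr_{j+1}^{1+\alpha}$.

\emph{Step 3: at most $C$ indices satisfy $b_j>\e_0d_j$.} Call such an index bad. For $j\ge C$ we have $\kappa r_j^\e\le\e_0d_j/2$. A bad $j\ge C$ therefore satisfies
$$
A_0\sum_{l\le j}2^{-(j-l)\e}\mu_l^\gamma\ge\e_0d_j/2\ge c .
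$$
Since $\mu_l\le C$, it follows that $A_0>0$, that $d_j\le CA_0$, and that $\mu_l\ge c$ for some $l\in[j-C,j]$. By Proposition \ref{prop:lip}, $|u|\ge cr_l$ on a ball of radius $cr_l$ contained in $B_{3r_l}\setminus B_{cr_l}$. Hence there is a fixed integer $n$ such that every bad $j\ge C$ satisfies
$$
d_{j+n}-d_{j-n}\ge\sum_{\sigma_i=0}A_i\int|u|^{p_i-2}(\chi_{r_{j-n}}-\chi_{r_{j+n}})k_i\,dy\ge cA_0 .
$$
If there are $K$ such indices at mutual distance at least $2n$, the largest satisfies $c(K-1)A_0\le d_j\le CA_0$. So $K\le C$.

Steps 2 and 3 give $S_j\le4^CS_0\le C$.
\end{proof}

\subsection{Proof of the main result in Case I}
\begin{proof}
Apply Lemma \ref{lem:red} at $x_0$. If $\tau=0$, then \eqref{goal} holds with $\xi=0$. Otherwise Proposition \ref{prop:camp}, applied to $v$, gives $\xi$ with $|\xi|\le C\tau$ and
$$
|u(x)-u(x_0)-\xi\cdot(x-x_0)|\le C\tau^{1-\alpha}|x-x_0|^{1+\alpha}\qquad\text{in }B_\tau(x_0).
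$$
In $B_1\setminus B_\tau(x_0)$ the left-hand side is at most $C|x-x_0|^2$. This proves \eqref{goal}.
\end{proof}

\section{Case II: $p(1-s)<2$}\label{sec:II}
In this section $\sigma_1>0$. Let
$$
T_i(u)=\int_{|y|\ge1}\Big(\frac{|u(y)|^{p_i-1}}{|y|}+\mathbf 1_{\{p_i\ge2\}}|u(y)|^{p_i-2}\Big)k_i(y)\,dy .
$$
In Sections \ref{sub:flat}--\ref{sub:alt}, $u$ is a solution in $B_4$ with
\begin{equation}\label{class}
u(0)=0,\qquad|\nabla u|\le1\ \text{in }B_4,\qquad\sum_{\sigma_i>0}A_i\ge\frac12,\qquad\sum_iA_iT_i(u)\le T,
\end{equation}
and constants may depend also on $T$. The letter $e$ denotes a unit vector.

The strength of the equation at scale $r$ is $\Lambda(r)=\sum_{\sigma_i>0}A_ir^{-\sigma_i}$. We have $\Lambda(1)\ge1/2$ and, for $0<\rho\le r\le1$,
\begin{equation}\label{Lambda}
\Big(\frac r\rho\Big)^{\theta}\Lambda(r)\le\Lambda(\rho)\le\Big(\frac r\rho\Big)^{\sigma_1}\Lambda(r),\qquad\sum_iA_i\int_{r/2}^5\tau^{-1-\sigma_i}d\tau\le C\Lambda(r).
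\end{equation}
Let $x\in B_1$, $r\le1$ and $|a-u(x)|\le r$. Then $|a-u(y)|\le3|x-y|$ for $y\in B_4\setminus B_{r/2}(x)$. So \eqref{DF}, \eqref{class} and \eqref{Lambda} give
\begin{equation}\label{F1}
|\nabla_xF^r(x,a)|+\sum_{p_i\ge2}A_i\,\partial_aF_i^r(x,a)\le C\Lambda(r).
\end{equation}
If $p_i<2$, then $|F_i^r(x,a)-F_i^r(x,b)|\le C\rho^{p_i-1}r^{-s_ip_i}=C\rho^{1-\sigma_i}(\rho/r)^{s_ip_i}$ for $|a-b|\le\rho$. Consequently,
\begin{equation}\label{F2}
|F^r(x,u(x))-F^r(y,u(y))|\le C\rho\Lambda(\rho)(\rho/r)^\theta\qquad\text{for }x,y\in B_1,\ \rho=|x-y|\le r\le1 .
\end{equation}

\subsection{Flatness of the gradient}\label{sub:flat}
\begin{prop}\label{prop:flat}
There is $\e_1>0$ such that if $B_r(x_0)\subset B_1$ and $\osc_{B_r(x_0)}(u-e\cdot x)\le\e_1r$, then $|\nabla u-e|\le1/4$ a.e.\ in $B_{r/2}(x_0)$.
\end{prop}
\begin{proof}
For $x_1\in B_{r/2}(x_0)$ let
$$
\phi(x,y)=e\cdot(x-y)+\frac r4\,\omega\Big(\frac{|x-y|}r\Big)+\frac{|x-x_1|^2}r .
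$$
It suffices to show that $u(x)-u(y)\le\phi(x,y)$ for $x,y\in\overline{B_r(x_0)}$, and then to take $x=x_1$.

Suppose that $u(x)-u(y)-\phi(x,y)$ has a positive maximum at $(\bx,\by)$. Then $0<\rho=|\bx-\by|\le12\e_1r$ and $|\bx-x_1|^2\le2\rho r$. Let $\lambda=\sqrt{\rho r}$. For small $\e_1$, the balls $B_\lambda(\bx)$ and $B_\lambda(\by)$ lie in $B_r(x_0)$, and $|\nabla_x\phi|,|\nabla_y\phi|\ge1/2$ at $(\bx,\by)$. In $B_\lambda(\bx)$ the gradient of the quadratic term is at most $C\lambda/r=C\rho/\lambda$. The linear term does not contribute to (ii) or (iii) of Lemma \ref{lem:two}. By \eqref{omega}, that lemma applies with $L=1$ and $g=c(\rho/r)^\beta$.

If $\sigma_2\le0$, then \eqref{two2} and \eqref{Lambda} give $X_2\ge-C\rho\ge-C\rho\Lambda(\rho)(\rho/\lambda)^\theta$. In all cases \eqref{two1}, \eqref{two3} and \eqref{F2} yield
$$
0\ge\rho\Lambda(\rho)\big(c(\rho/r)^{\theta/4}-C(\rho/r)^{\theta/2}\big),
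$$
which is false for small $\e_1$.
\end{proof}

\subsection{A growth lemma for difference quotients}
For $0<|h|\le1$ let $v=\delta_hu/|h|$, so that $|v|\le1$ in $B_3$. Put $u^\vartheta=u+\vartheta\delta_hu$ and
$$
K=\sum_iA_iK_i,\qquad K_i(x,y)=k_i(x-y)\int_0^1J_i'(u^\vartheta(x)-u^\vartheta(y))\,d\vartheta .
$$
The kernel $K_i$ is symmetric. Wherever it is finite,
$$
\big[J_i(u(x+h)-u(y+h))-J_i(u(x)-u(y))\big]k_i(x-y)=|h|K_i(x,y)(v(x)-v(y)).
$$
By \eqref{J} and the Lipschitz bound, for $x,y\in B_3$,
\begin{equation}\label{Kbelow}
K_i(x,y)\ge c|x-y|^{-N-\sigma_i}\Big(\frac{|u(x)-u(y)|}{|x-y|}\Big)^P,
\end{equation}
and $K_i(x,y)\le C|x-y|^{-N-\sigma_i}$ if $p_i\ge2$.

Suppose that $|\nabla u-e|\le1/4$ in $B_{\tau+|h|}(x)\subset B_1$. Then $\partial_eu^\vartheta\ge3/4$ in $B_\tau(x)$. Integrating along lines parallel to $e$ gives $\int_{B_\tau(x)}|u^\vartheta(x)-u^\vartheta(y)|^{p_i-2}dy\le C\tau^{N+p_i-2}$, also for $p_i<2$. Under this assumption, therefore,
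\begin{equation}\label{Kabove}
\int_{B_\tau(x)\setminus B_{\tau/2}(x)}K(x,y)\,dy\le C\Lambda(\tau).
\end{equation}

Given a ball $B_r(x_0)$ and a function $w=b_1-b_2v$, with $b_1,b_2\in\R$, we define
\begin{gather*}
\mathcal R=B_{8r}(x_0)\setminus B_{2r}(x_0),\qquad G(x)=\fint_{\mathcal R}\Big|\frac{u(x)-u(y)}r\Big|^Pw(y)\,dy,\\
Y(x)=\frac{b_2}{|h|}\big(F^r(x+h,u(x+h))-F^r(x,u(x))\big).
\end{gather*}

\begin{Lemma}[Growth lemma]\label{lem:growth}
For each $H\ge1$ there is $\delta_0>0$ such that the following holds for $0<\delta\le\delta_0$. Let $B_{8r}(x_0)\subset B_1$ and $|h|\le r$, and let $|\nabla u-e|\le1/4$ in $B_{4r}(x_0)$. Suppose that $w\ge0$ in $B_{8r}(x_0)$, that $\fint_{\mathcal R}w\ge1/H$, and that
\begin{equation}\label{Ylow}
Y\ge\Lambda(r)\big(G/H-H\delta\big)\qquad\text{in }B_r(x_0)\cap\{w<\delta\}.
\end{equation}
Then $w\ge\delta/4$ in $B_{r/2}(x_0)$.
\end{Lemma}
\begin{proof}
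Constants in this proof may depend on $H$. Let $\varphi$ be Lipschitz with compact support in $B_r(x_0)$. Testing the equation with $\varphi(\cdot-h)-\varphi$ gives
$$
\frac12\iint K(x,y)\chi_r(x-y)(w(x)-w(y))(\varphi(x)-\varphi(y))\,dx\,dy=\int Y\varphi\,dx .
$$
We change variables so that $B_r(x_0)$ becomes $B_1$, divide by $\Lambda(r)$, and denote the new kernel by $\hat K$. By \eqref{Lambda}, \eqref{Kbelow} and \eqref{Kabove}, for $x\in B_1$,
\begin{gather*}
\int|x-y|^2\hat K(x,y)\,dy\le C,\\
\hat K(x,x+z)\ge c|z|^{-N-\theta}\quad\text{for }z\in\mathcal C:=\{z\in B_{1/2}:|e\cdot z|\ge|z|/2\}.
\end{gather*}

Take $\varphi=\eta^2f$, where $f=(b-w)_+$, $0<b\le\delta$, and $\eta\in C_0^\infty(B_1)$ with $0\le\eta\le1$. We have $f\le\delta$ in $B_2$, and
$$
-(w(x)-w(y))(\varphi(x)-\varphi(y))\ge(\eta f(x)-\eta f(y))^2-f(x)f(y)(\eta(x)-\eta(y))^2 .
$$
With \eqref{Ylow} and the symmetry of $\hat K$, this gives
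\begin{equation}\label{cacc}
\iint\hat K(\eta f(x)-\eta f(y))^2dx\,dy+\int G\eta^2f\,dx\le C\delta^2(1+\|\nabla\eta\|_\infty^2)\,|\{w<b\}\cap\operatorname{supp}\eta| .
\end{equation}
For $|\zeta|\ge1$ we have $\int_{\mathcal C}(1-\cos(\zeta\cdot z))|z|^{-N-\theta}dz\ge c|\zeta|^\theta$. By Plancherel's theorem and the Sobolev inequality, the right-hand side of \eqref{cacc} therefore also controls $\|\eta f\|^2_{L^{2N/(N-\theta)}}$.

Let $Z_n=\{w<(1+2^{-n})\delta/4\}\cap B_{1/2+2^{-n-2}}$. The usual choices of $b$ and $\eta$ give
$$
|Z_{n+1}|^{1-\theta/N}\le C16^n|Z_n| .
$$
So $|Z_n|\to0$, which is the assertion, provided that $|Z_0|$ is below a fixed threshold.

To see that it is, use \eqref{cacc} with $b=\delta$ and $\eta=1$ in $B_{3/4}$. This gives $\int_{Z_0}G\le C\delta$. In the new variables, with $u$ divided by $r$, we have $\partial_eu\ge3/4$ in $B_1$. Hence $|\{x\in B_1:|u(x)-a|\le\tau\}|\le C\tau$ for all $a\in\R$ and $\tau>0$. It follows that $\int_{Z_0}|u(x)-a|^Pdx\ge c|Z_0|^{P+1}$ for every $a$. Thus $c|Z_0|^{P+1}\le\int_{Z_0}G\le C\delta$, and it suffices to take $\delta_0$ small.
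\end{proof}

\subsection{The alternative}\label{sub:alt}
We first show that an almost maximal gradient at one point makes the solution flat at a fixed scale.

\begin{prop}[Propagation of flatness]\label{prop:prop}
There are $\delta,r_1\in(0,1/8)$ with the following property. Let $x_0\in B_{1/2}$ be a point of differentiability of $u$ and a Lebesgue point of $\nabla u$. If $|\nabla u(x_0)|>1-\delta/4$ and $e=\nabla u(x_0)/|\nabla u(x_0)|$, then $|\nabla u-e|\le1/4$ a.e.\ in $B_{r_1}(x_0)$.
\end{prop}
\begin{proof}
Let $\Phi(\tau)=\fint_{B_\tau(x_0)}(1-\partial_eu)\,dx$. Since $|\nabla u|\le1$, we have $|\nabla u-e|^{N+1}\le2^N(1-\partial_eu)$. By Morrey's inequality and Proposition \ref{prop:flat}, there is $\e_2>0$ such that, for $\tau\le1/2$,
$$
\Phi(\tau)\le\e_2\quad\Longrightarrow\quad|\nabla u-e|\le1/4\ \text{ a.e.\ in }B_{\tau/2}(x_0).
$$
We take $\delta\le\e_2$, so that $\Phi(0+)<\e_2$. It suffices to prove that $\Phi<\e_2$ on $(0,2r_1]$.

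Otherwise, let $8r\le2r_1$ be the first radius at which $\Phi=\e_2$. Then $|\nabla u-e|\le1/4$ in $B_{4r}(x_0)$. Also $\fint_{\mathcal R}(1-\partial_eu)\ge\e_2$, because $\Phi(2r)\le\e_2$. Let $h=|h|e$ with $|h|\le r/4$, and let $w=1-v$. Then $0\le w\le2$ in $B_3$, and $\fint_{\mathcal R}w\ge\e_2/2$ for all small $h$.

We verify \eqref{Ylow}. Let $x\in B_r(x_0)$ with $w(x)<\delta$. Then $u(x+h)\ge u(x)$. By monotonicity in $a$, \eqref{F1} and \eqref{Lambda},
$$
\frac{F^1(x+h,u(x+h))-F^1(x,u(x))}{|h|}\ge-C\ge-\delta\Lambda(r),
$$
if $r_1$ is small in terms of $\delta$. The rest of $Y(x)$ is $\sum_iA_iY_i$, where
$$
Y_i=\int\frac{J_i\big(a+|h|(w(y)-w(x))\big)-J_i(a)}{|h|}\,\tilde k_i(x-y)\,dy,
$$
with $a=u(x)-u(y)$ and $\tilde k_i=(\chi-\chi_r)k_i$. Note that $\tilde k_i(x-y)=k_i(x-y)$ for $y\in\mathcal R$. If $p_i\ge2$, the two bounds on $K_i$ give
$$
Y_i\ge cr^{-\sigma_i}G(x)-C\delta\int_{r/2}^1\tau^{-1-\sigma_i}d\tau .
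$$

If $p_i<2$, we have no upper bound for $K_i$ outside the flat region, and we use summation by parts instead. Put $n(y)=(|a|+|h|)^{p_i-2}$. By \eqref{J},
$$
c|b|\,n\le|h|^{-1}|J_i(a+|h|b)-J_i(a)|\le C|b|^{p_i-1}n\qquad\text{for }|b|\le2 .
$$
So the quotient in $Y_i$ is at least $(cw(y)-C\delta^{p_i-1})n(y)$. Distinguishing $w(y)\le1/2$ and $w(y)>1/2$, we also get
$$
n(y)\le C\,\frac{J_i(a)-J_i(a-|h|v(y))}{|h|}+C'w(y)n(y).
$$
Since $a-|h|v(y)=u(x)-u(y+h)$, a change of variables shows that
\begin{align*}
\int\big[J_i(a)-J_i(a-|h|v(y))\big]\tilde k_i(x-y)\,dy&=\int J_i(a)\big[\tilde k_i(x-y)-\tilde k_i(x-y+h)\big]dy\\
&\le C|h|r^{-\sigma_i}.
\end{align*}
Hence $\int n\tilde k_i\le Cr^{-\sigma_i}+C\int wn\tilde k_i$. Moreover, $\int wn\tilde k_i\ge cr^{-\sigma_i}\fint_{\mathcal R}w$. For $\delta$ small in terms of $\e_2$, we conclude that
$$
Y_i\ge(c-C\delta^{p_i-1})\int wn\tilde k_i\,dy-C\delta^{p_i-1}r^{-\sigma_i}\ge cr^{-\sigma_i}\fint_{\mathcal R}w\ge cr^{-\sigma_i}G(x).
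$$

Summing and using \eqref{Lambda}, we obtain \eqref{Ylow} with some $H\ge2/\e_2$ independent of $\delta$, $r$ and $h$. We now fix $\delta\le\delta_0(H)$, and then $r_1$. Lemma \ref{lem:growth} gives $w(x_0)\ge\delta/4$ for all small $h$. Letting $h\to0$, we find $|\nabla u(x_0)|\le1-\delta/4$, a contradiction.
\end{proof}

In the flat region we improve the oscillation of $v$. The iteration runs only over scales close to $|h|$. There the H\"older bound \eqref{F2} suffices to control the distant points.

\begin{prop}[Regularity of flat solutions]\label{prop:C1a}
Let $x_0\in B_{1/2}$, and let $|\nabla u-e|\le1/4$ in $B_{r_1}(x_0)$. There is $\alpha_1>0$ such that, for each $x_1\in B_{r_1/2}(x_0)$, some $\xi$ with $|\xi|\le1$ satisfies
$$
|u(x_1+h)-u(x_1)-\xi\cdot h|\le C|h|^{1+\alpha_1}\qquad\text{for }|h|\le1 .
$$
\end{prop}
\begin{proof}
Let $h$ be small and put $R=r_1/8$. For $n\in\mathbb Z$ let $\rho_n=16^{-n}|h|^{1-\theta/4}$ and $M_n=2\cdot16^{-n\gamma}$, with $\gamma\in(0,1)$ to be chosen. We construct nested intervals $I_n$ of length $M_n$ that contain the values of $v$ in $B_{\rho_n}(x_1)\cap B_3$. For $n\le0$ let $I_n=[-M_n/2,M_n/2]$.

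Suppose that $I_n$ is known, where $n\ge0$ and $r:=\rho_n/8\ge|h|$. We will apply Lemma \ref{lem:growth} in $B_r(x_1)$. Let $w$ be one of $(\max I_n-v)/M_n$ and $(v-\min I_n)/M_n$, chosen so that $\fint_{\mathcal R}w\ge1/2$. Then $0\le w\le1$ in $B_{8r}(x_1)$, and $w(y)\ge1-(2|y-x_1|/r)^\gamma$ in the rest of $B_3$. For $x\in B_r(x_1)$,
$$
Y(x)=\int K(x,y)(w(y)-w(x))(\chi_R-\chi_r)(x-y)\,dy\pm\frac{F^R(x+h,u(x+h))-F^R(x,u(x))}{M_n|h|} .
$$
We have $M_n\ge|h|^{\theta/4}$ and $\Lambda(|h|)\le(r/|h|)^2\Lambda(r)\le|h|^{-\theta/2}\Lambda(r)$. By \eqref{F2}, the last term is thus at most $C|h|^{\theta/4}\Lambda(r)$ in absolute value. If $w(x)<\delta$, then \eqref{Kbelow}, \eqref{Kabove} and \eqref{Lambda} give
$$
\frac{Y(x)}{\Lambda(r)}\ge cG(x)-C\delta-C\sum_{l\ge0}2^{-l\theta}\big(2^{(l+3)\gamma}-1\big)-C|h|^{\theta/4}.
$$
For $\gamma$ and $|h|$ small in terms of $\delta$, this is \eqref{Ylow} with some $H\ge2$ independent of $\delta$. We take $\delta=\delta_0(H)$ and require also $16^{-\gamma}\ge1-\delta/4$. Lemma \ref{lem:growth} gives $w\ge\delta/4$ in $B_{\rho_{n+1}}(x_1)$, which produces $I_{n+1}$.

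The last $n$ with $\rho_n\ge8|h|$ has $M_n\le C|h|^{\alpha_1}$, where $\alpha_1=\gamma\theta/4$. Hence $|v(x_1+h)-v(x_1)|\le C|h|^{\alpha_1}$, that is,
$$
|\delta_{2h}u(x_1)-2\delta_hu(x_1)|\le C|h|^{1+\alpha_1}
$$
for all small $h$. If $u$ is differentiable at $x_1$, summing this over the increments $2^{-l}h$ gives the assertion with $\xi=\nabla u(x_1)$. For the other points it follows by approximation. For $|h|$ not small it follows from the Lipschitz bound.
\end{proof}

With $\lambda=r_1/8$, the last two propositions give the following alternative.

\begin{Corollary}\label{cor:alt}
There are $\delta_1,\lambda\in(0,1/2)$, $\alpha_1>0$ and $C$, depending only on $N,s,p,t,q$ and $T$, such that every solution satisfying \eqref{class} has one of the following properties:
\begin{enumerate}
\item[(a)] $|\nabla u|\le1-\delta_1$ a.e.\ in $B_{4\lambda}$;
\item[(b)] $|u(x)-\xi\cdot x|\le C|x|^{1+\alpha_1}$ in $B_1$, for some $\xi$ with $|\xi|\le1$.
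\end{enumerate}
\end{Corollary}

\subsection{Proof of the main result in Case II}
\begin{proof}
Constants are again universal. Let $u$ satisfy \eqref{bounds} and let $x_0\in B_{1/2}$. By Theorem \ref{teo:lip}, we may replace $u$ by $(u(x_0+\cdot/16)-u(x_0))/C$ and assume that
$$
u(0)=0,\qquad|\nabla u|\le1\ \text{in }B_4,\qquad T_i(u)\le C .
$$
This changes $A_2/A_1$ only by a universal factor.

Put $r_0=1$ if $\sigma_2>0$, and $r_0=A_1^{2/\sigma_1}$ if $\sigma_2\le0$. Let $\lambda\in(0,1/2)$ and $0<\alpha\le\theta/(2P)$ satisfy $\lambda^\alpha\ge1/2$. Define
$$
\rho_j=r_0\lambda^j,\qquad\mu_j=\lambda^{j\alpha}\ge\rho_j^\alpha,\qquad u_j(y)=\frac{u(\rho_jy)}{\mu_j\rho_j}.
$$
The coefficients of the equation for $u_j$ have ratio
$$
\frac{A_2^{(j)}}{A_1^{(j)}}=\frac{A_2}{A_1}\,\mu_j^{q-p}\rho_j^{\sigma_1-\sigma_2}.
$$

We claim that if $|\nabla u_l|\le1$ in $B_4$ for all $l\le j$, then $u_j$ satisfies \eqref{class} with a universal $T$, independent of $\lambda$, $\alpha$ and $j$. Indeed, the hypothesis gives
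\begin{equation}\label{ujgrowth}
|u_j(y)|\le\min\big(2|y|^{1+\alpha},\ |y|/\mu_j\big)\qquad\text{for }1\le|y|\le1/\rho_j .
\end{equation}
By scaling, the region $|y|\ge1/\rho_j$ contributes at most $\mu_j^{1-p_i}\rho_j^{\sigma_i}T_i(u)$ to $T_i(u_j)$. If $\sigma_i>0$, then $\alpha P\le\sigma_i/4$, and the first bound in \eqref{ujgrowth} gives $T_i(u_j)\le C$. This proves the claim when $\sigma_2>0$.

If $\sigma_2\le0$, the second bound in \eqref{ujgrowth} gives $1+T_2(u_j)\le C\mu_j^{1-q}\rho_j^{\sigma_2}(1+|\log\rho_j|)$. Since $\mu_j^{1-p}\le\rho_j^{-\sigma_1/4}$ and $\rho_j^{\sigma_1/2}\le A_1$, we find
$$
\frac{A_2^{(j)}}{A_1^{(j)}}\le\frac{A_2}{A_1}\rho_j^{3\sigma_1/4}\le1,\qquad A_2^{(j)}T_2(u_j)\le C\frac{A_2}{A_1}\rho_j^{3\sigma_1/4}(1+|\log\rho_j|)\le C .
$$
The claim follows.

Now take $\delta_1,\lambda,\alpha_1$ from Corollary \ref{cor:alt} for this $T$. Choose $\alpha\le\min(\alpha_1,\theta/(2P))$ with $\lambda^\alpha\ge1-\delta_1$. If $u_j$ has property (a), then $|\nabla u_{j+1}|\le1$ in $B_4$, and the argument can be repeated. If this happens for all $j$, then $|u(x)|\le Cr_0^{-\alpha}|x|^{1+\alpha}$ in $B_1$.

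Otherwise, let $j$ be the first index for which (a) fails. By (b) and \eqref{ujgrowth}, $|u_j(y)-\xi\cdot y|\le C|y|^{1+\alpha}$ for $|y|\le1/\rho_j$. This means that
$$
|u(x)-\mu_j\xi\cdot x|\le Cr_0^{-\alpha}|x|^{1+\alpha}\qquad\text{in }B_1 .
$$
Finally, $r_0^{-\alpha}=1$ if $\sigma_2>0$, and $r_0^{-\alpha}\le1/A_1=1+A_2/A_1$ if $\sigma_2\le0$. This proves \eqref{goal} and completes the proof of Theorem \ref{teo:main}.
\end{proof}

\end{document}
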